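# Entropy classifies the modular flows of free fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Tomita's theorem, a faithful normal state on a von Neumann algebra generates a flow. We decide when two such flows are isomorphic for quasi-free fermionic states whose one-particle modular Hamiltonians have absolutely continuous spectrum. These are ergodic states on the hyperfinite type III$_1$ factor, and they include thermal Fermi gases and the vacuum of a free Fermi field in a Rindler wedge. The dynamical entropy is a complete invariant, and an inequality of entropies is necessary and sufficient for one flow to embed in another. These statements are the analogues, for modular flow, of the theorems of Ornstein and Sinai.

## 1. Introduction

Let $\mathcal A$ be a factor with separable predual, $\omega$ a faithful normal state, and $\Delta$ the modular operator of the GNS vector $\Omega$. Tomita's theorem [1], of which Sorce [2] gave a short proof, makes
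$$\tau_t(x)=\Delta^{-it}x\Delta^{it}$$
a flow of automorphisms of $\mathcal A$. The flow determines $\omega$ through the KMS condition. Classifying modular flows is therefore the same as classifying pairs $(\mathcal A,\omega)$ up to state-preserving isomorphism. On a type III$_1$ factor, any two faithful normal states are approximately unitarily conjugate [3], and a generic state is *ergodic*, meaning that its flow fixes only the scalars [4]. Exact conjugacy of ergodic states is much less understood.

The standard examples come from free fermions. Given a self-adjoint operator $H$ on a nonzero separable Hilbert space, consider the quasi-free state of the CAR algebra with
$$\omega_H(a^*(f)a(g))=\langle g,n(H)f\rangle,\qquad n(E)=\frac1{1+e^E}.$$
Let $\mathcal A_H$ be the von Neumann algebra of its GNS representation. The modular flow is $\tau_t(a^*(f))=a^*(e^{itH}f)$. Suppose that $H$ has purely absolutely continuous spectrum, with multiplicity function $m_H$. Then $\mathcal A_H$ is the hyperfinite III$_1$ factor and $\omega_H$ is ergodic. The dynamical entropy [5, 6] of $\tau_1$ is an invariant of the state. By [7, 8], it equals
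$$h(H)=\frac1{2\pi}\int S(E)\,m_H(E)\,dE\in(0,\infty],\qquad S=-n\log n-(1-n)\log(1-n).$$

We prove that there is no other invariant:
$$(\mathcal A_{H_1},\omega_{H_1})\cong(\mathcal A_{H_2},\omega_{H_2})\quad\Longleftrightarrow\quad h(H_1)=h(H_2).$$
We also prove that the first flow embeds in the second exactly when $h(H_1)\le h(H_2)$. For example, hopping fermions on $\mathbb Z^2$ at any positive temperature are isomorphic to the vacuum of a free Dirac field in a four-dimensional Rindler wedge, with time evolution carried to boosts. Absolute continuity is needed, since singular spectrum contributes no entropy. Bosonic and interacting fields are not treated.

The classical model is Ornstein's theorem for Bernoulli shifts and flows [9]. The closest noncommutative result is that of Nicoara and Popa [10], who showed that entropy classifies the Connes–Størmer Bernoulli shifts of the hyperfinite II$_1$ factor. Vaes and Verraedt [11] discuss the corresponding problem for shifts preserving an almost periodic product state. All those shifts contain a classical Bernoulli shift of full entropy. An ergodic modular flow has no nontrivial invariant commutative subalgebra, and its centralizer is trivial. We know of no earlier isomorphism theorem of Ornstein type for such flows.

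The proof ends with the Baire category argument of Burton and Rothstein, as presented in [12]. Its raw material is a large group of state-preserving automorphisms, generated by conserved charges $\int\tau_t(V)\,dt$. They are constructed by the commutator estimate familiar from spin systems [13, section 6.2]. Rokhlin towers are simulated by slow density fluctuations, using a central limit theorem of the kind in [14]. Two other steps resemble ideas from quantum thermodynamics: energy-conserving block codes [15] and the repeated use of one ancilla [16].

Section 2 fixes notation and collects the known results that are used. Section 3 contains the proof, with the main result stated as theorem 3.14.

## 2. Background material

**Remark 2.1.** All the systems above fit inside a single one. Let $\Lambda=(0,\infty)\times\mathbb N$, with Lebesgue measure on each *sheet* $(0,\infty)\times\{i\}$, and call the first coordinate $E$. From now on, $(\mathcal A,\omega)$ is the pair associated with multiplication by $E$ on $L^2(\Lambda)$. For a Borel set $X\subset\Lambda$, put
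$$\mathcal A(X)=\{a(f),a^*(f):f\in L^2(X)\}'',\qquad h(X)=\frac1{2\pi}\int_XS(E)\,dE.$$
Exchanging particles and holes replaces $H$ by $|H|$ without changing the pair or its entropy. So each pair in the introduction is $(\mathcal A(X),\omega)$ for some $X$ contained in the even-numbered sheets. We write $\langle x,y\rangle=\omega(x^*y)$ and $\|x\|_2=\langle x,x\rangle^{1/2}$. Distances refer to this norm unless stated otherwise.

We also use *frozen models*. Such a model has finitely many sheets, each assigned a number $E_i$. Its state $\omega_0$ is quasi-free with constant occupation $n(E_i)$ on sheet $i$. Its modular flow $\gamma_t$ multiplies sheet $i$ by $e^{itE_i}$. There, $\tau_t$ still denotes the flow induced by $e^{itE}$, and $\|\cdot\|_2$ refers to $\omega_0$.

**Lemma 2.2.** *For any self-adjoint $H$, the following hold.*

1. *$\omega_H$ is the unique KMS state at inverse temperature one for the flow induced by $e^{itH}$ on the CAR C\*-algebra.*
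2. *$\omega_H$ vanishes on odd elements and obeys Wick's rule. In particular, it factorizes over orthogonal $H$-invariant subspaces.*
3. *For trace class $A$, let $d\Gamma(A)$ be its second quantization and put $Q(A)=d\Gamma(A)-\operatorname{tr}(n(H)A)$. Then $[Q(A),Q(B)]=d\Gamma([A,B])$. The moment $\omega_H(Q(A_1)\cdots Q(A_r))$ is a signed sum over permutations without fixed points. Each cycle contributes the trace of the corresponding product of the $A_i$, interleaved with factors $n(H)$ or $1-n(H)$.*

*Proof.* See [13, sections 5.2 and 5.3.1]. The moment formula is Wick's rule for rank-one $A_i$, extended by continuity. ∎

**Remark 2.3.** Adapting the terminology of [2], call $z\in\mathcal A$ *tidy*, with bandwidth $r$, if $z\Omega$ lies in the spectral subspace of $\log\Delta$ for $[-r,r]$. Fields with test functions of bounded energy are tidy, as are their products. Tidiness substitutes for the trace property in estimates.

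**Lemma 2.4.** *If $z$ is tidy with bandwidth $r$, then for all $y\in\mathcal A$,*
$$\|z^*\|_2\le e^{r/2}\|z\|_2,\qquad \|yz\|_2\le e^{r/2}\|z\|\,\|y\|_2.$$
*There is also an $\omega$-preserving conditional expectation $\mathcal E_X:\mathcal A\to\mathcal A(X)$. It commutes with $\tau$ and is the orthogonal projection for $\|\cdot\|_2$.*

*Proof.* Use $z^*\Omega=J\Delta^{1/2}z\Omega$, the relation $J\mathcal AJ=\mathcal A'$, and the bound $\|\tau_\zeta(z)\|\le e^{r|\operatorname{Im}\zeta|}\|z\|$ for bounded functions of exponential type. For the expectation, see [17, theorem IX.4.2]. ∎

**Remark 2.5.** The necessity of the entropy conditions is already known.

**Lemma 2.6.** *If there is a normal state-preserving embedding $\mathcal A(X)\to\mathcal A(Y)$ commuting with $\tau$, then $h(X)\le h(Y)$.*

*Proof.* The Connes–Narnhofer–Thirring entropy of $\tau_1$ on $\mathcal A(X)$ is $h(X)$ by [8]. This entropy does not increase on restriction to an invariant subalgebra with a state-preserving expectation [18, section 3.2]. ∎

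**Remark 2.7.** The remaining two lemmas let us integrate derivations and build towers for classical flows.

**Lemma 2.8.** *Let $\delta$ be a \*-derivation on a dense unital \*-subalgebra of a C\*-algebra, all of whose elements are analytic for $\delta$. If $\|x+\lambda\delta x\|\ge\|x\|$ for all such $x$ and all real $\lambda$, then $\delta$ is closable and its closure generates a group of automorphisms.*

*Proof.* See [13, proposition 3.1.15 and theorem 3.2.50]. ∎

**Lemma 2.9.** *Consider an aperiodic measure-preserving flow on a standard probability space, and let $N,\varepsilon>0$. There is a measurable function $\xi$, defined on a set of measure greater than $1-\varepsilon$ and uniformly distributed in $[0,N)$, which becomes $\xi+s$ under the time-$s$ map whenever $\xi+s\in[0,N)$.*

*Proof.* This is the Rokhlin lemma for flows [19]. ∎

## 3. A proof of the isomorphism theorem

We will construct a group $\mathcal G$ of state-preserving automorphisms of $\mathcal A$ and prove two facts about it. First, if $h(X)\le h(Y)$, it can move any finite subset of $\mathcal A(X)$ close to $\mathcal A(Y)$. Second, the correlations that one of its elements produces within a subsystem can be reproduced using an ancilla of arbitrarily small entropy. A category argument then turns these approximate statements into an exact one.

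**Definition 3.1.** A *word* is a finite sum of expressions
$$\int a^\#(e^{it_1E}f_1)\cdots a^\#(e^{it_dE}f_d)\,d\mu(t_1,\dots,t_d),$$
where $d\ge0$, each $a^\#$ is $a$ or $a^*$, each $f_j\in C_c^\infty(\Lambda)$, and $\mu$ is a finite complex measure. It is *even* if all its degrees $d$ are even. An *interaction* is an even self-adjoint word. In a frozen model, interactions are also required to be $\gamma$-invariant.

**Proposition 3.2.** *Let $V$ be an interaction, and define on words*
$$\delta_V(x)=i\int[\tau_t(V),x]\,dt.$$

1. *The closure of $\delta_V$ generates automorphisms $\alpha^V_u$ which commute with $\tau$ and with parity, and which preserve the state.*
2. *If $x(u)$ is a continuous, piecewise $C^1$ path of words and $\delta_Vx(u)$ is continuous, then*
$$\|\alpha^V_1(x(0))-x(1)\|_2\le\int_0^1\|\delta_Vx(u)-x'(u)\|_2\,du.\tag{1}$$
3. *For any initial word $x(0)$, a piecewise linear path of words makes the right side of (1) arbitrarily small.*

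*Proof.* For fields $x_1,\dots,x_p,y$ with $p$ even,
$$[x_1\cdots x_p,y]=\sum_j(-1)^j\{x_j,y\}\,x_1\cdots\widehat{x_j}\cdots x_p.\tag{2}$$
The anticommutators arising in $\delta_V$ are Schwartz functions of a time difference, so $\delta_V$ maps words to words. Normalize the finitely many test functions in $V$ and $x$ to have norm one, and let $p$ and $d$ bound the respective degrees. Applied to a term of degree $d'$, the derivation raises the degree by at most $p$ and multiplies the total mass of the measures by at most $Cd'$. Hence
$$\|\delta_V^N(x)\|\le C_xC^N\prod_{j<N}(d+jp),$$
and $x$ is analytic. Since $\delta_V$ is a pointwise limit of inner \*-derivations, lemma 2.8 applies. The derivation commutes with $\tau$, with parity, and in a frozen model with $\gamma$. So does its flow, which preserves the state by uniqueness of the KMS state and therefore extends to the von Neumann algebra.

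For (1), differentiate $\alpha^V_{1-u}(x(u))$. For the last assertion, interpolate $\alpha^V_u(x(0))$ linearly on a fine grid. Then replace the nodes after the first by words close to them in the graph norm. ∎

**Definition 3.3.** Let $\mathcal G$ be the closure in $\operatorname{Aut}(\mathcal A,\omega)$, for pointwise $\|\cdot\|_2$-convergence, of the group generated by the $\alpha^V_1$. An automorphism is *supported on $X$* if it preserves $\mathcal A(X)$ and fixes $\mathcal A(\Lambda\setminus X)$ pointwise.

**Remark 3.4.** By (2), $\alpha^V$ is supported on any open set containing the supports of the test functions of $V$.

The group $\mathcal G$ contains the *swap* of a Borel subset $B$ of one sheet with its copy on another. To see this, take $V=a^*(f)a(f)$ with $f=(\phi,-\phi)/\sqrt2$ on the two sheets. Then $\alpha_1^V$ multiplies the antisymmetric component by $e^{2\pi i|\phi|^2}$, and we let $2|\phi|^2\to1_B$ almost everywhere. Countable products of disjoint swaps also lie in $\mathcal G$.

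**Definition 3.5.** Fix a real $g\in C_c^\infty(0,1)$ with $\int g^2=1$. Let $F(s)$ be the centered stationary Gaussian process with covariance $\int g(t-s)g(t-s')\,dt$. Its translation flow is mixing, and $F(s)$ is independent of $F(0)$ for $|s|\ge1$. A *clock polynomial* $c$ is a real polynomial in finitely many values of $F$, and $c(s)$ denotes its translate by $s$. These polynomials are dense in the real $L^4$ space of the process.

To realize the clock on an open interval $I$ of a sheet, choose $f\in C_c^\infty(I)$ with $2\pi\int|f|^4n(1-n)=1$, where $n$ is the occupation function of the state in use. Put $y=Q(|f\rangle\langle f|)$, and for integers $P\ge1$ put
$$F_P(s)=P^{-1/2}\int g(t/P-s)\,\tau_t(y)\,dt.$$
Let $c_P$ be the interaction obtained by substituting $F_P$ for $F$ in $c$ and symmetrizing products. Then $\tau_{Ps}(c_P)=c(s)_P$.

**Proposition 3.6.** *The following hold for $\omega$, and also in any frozen model.*

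1. *As $P\to\infty$, the joint moments of $F_P$ converge to those of $F$, locally uniformly in the times. Each moment is bounded uniformly in $P$ and in the times.*
2. *Let $V_P$ be interactions not involving the clock's sheet, with*
$$\sup_P\int|\langle V_P,\tau_t(V_P)\rangle|\,dt<\infty.\tag{3}$$
*Then $\|\delta_{c_PV_P}(e_P)\|_2\to0$ for all clock polynomials $c,e$.*

*Proof.* Write $\Pi_t=|e^{itE}f\rangle\langle e^{itE}f|$. Then $F_P(s)=Q(A_s)$, where
$$A_s=P^{-1/2}\int g(t/P-s)\Pi_t\,dt.$$
The operator $\int\Pi_t\,dt$ is multiplication by $2\pi|f|^2$, so $\|A_s\|=O(P^{-1/2})$. Rapid decay of $\operatorname{tr}(\Pi_t\Pi_{t'})$ gives $\|A_s\|_{\rm HS}=O(1)$. In lemma 2.2, all cycles are therefore bounded, and those of length at least three tend to zero. The two-cycles converge to the covariance of $F$, because $\int\langle y,\tau_t(y)\rangle\,dt=1$. This proves the first assertion.

By antisymmetry,
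$$[A_s,A_0]=\frac1{2P}\iint\Big(g(\tfrac tP-s)g(\tfrac{t'}P)-g(\tfrac{t'}P-s)g(\tfrac tP)\Big)[\Pi_t,\Pi_{t'}]\,dt\,dt'.$$
The scalar factor is $O(|t-t'|/P)$. It vanishes unless one of $t,t'$ lies in $[0,P]$ and $|t-t'|\ge(|s|-1)P$. The trace norm of $[\Pi_t,\Pi_{t'}]$ decays rapidly in $t-t'$. Hence the trace norm of $[A_s,A_0]$ is at most $CP^{-1}(1+|s|)^{-2}$. The Leibniz rule and lemma 2.2 give
$$\|[c(s)_P,e_P]\|_2\le C'P^{-1}(1+|s|)^{-2}.$$
Now
$$\delta_{c_PV_P}(e_P)=i\int[c(t/P)_P,e_P]\,\tau_t(V_P)\,dt.$$
The state factorizes between the clock's sheet and the others. By (3), the squared norm of this integral is $O(P^{-1})$. ∎

**Remark 3.7.** We next build a code in a frozen model. Fix positive energies $E_0,\dots,E_3$, a positive integer $k$, and positive rational widths $w_0=1,w_1,w_2,w_3$, satisfying
$$E_0=E_1+k(E_2-E_3),\qquad w_0=w_1+k(w_2-w_3),\qquad S(E_0)<\sum_{i=1}^3w_iS(E_i).\tag{4}$$
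Particles on sheets $1,2,3$ are given the three unit vectors of $\mathbb Z^3$ as *charges*. Particles on sheet $0$ have charge $q_0=(1,k,-k)$. We also allow $R$ auxiliary copies of sheets $1,2,3$, with the same energies, widths and charges. Energy and parity are functions of charge, so a charge-conserving operator is even and $\gamma$-invariant.

An *$L$-block* consists of $Lw_i$ orthonormal modes on each of these sheets, where $L$ is such that these numbers are integers.

**Lemma 3.8.** *For every $\varepsilon>0$, there are $L$, $R$, and a charge-conserving unitary $v$ in the algebra of an $L$-block with the following property. For each unit vector $\phi$ in the span of the sheet-$0$ modes, $va^*(\phi)v^*$ is within $\varepsilon$ of an odd contraction built from the modes on sheets $1,2,3$.*

*Proof.* Fix an integer $\ell>4/\varepsilon^2$. Let $\mathfrak F_0$ be the Fock space of the sheet-$0$ modes, with number operator $N_0$. Let $z_j$ project onto $j\ell\le N_0<(j+1)\ell$, and put $\mathcal C=\bigoplus_j\mathcal B(z_j\mathfrak F_0)$. For $x=a^*(\phi)$, the contraction $x^\circ=\sum_jz_jxz_j\in\mathcal C$ satisfies
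$$x-x^\circ=x\,1[N_0\equiv-1\bmod\ell].$$
Thus $\|x-x^\circ\|_2<\varepsilon/2$ for large $L$, uniformly in $\phi$.

We represent $\mathcal C$ on the Fock space $\mathfrak F$ of sheets $1,2,3$. Let $p_j$ be the probability of a single occupation basis vector of $\mathfrak F_0$ with $N_0=j\ell$. Let $t(q)$ be the normalized Boltzmann weight of a single basis vector of $\mathfrak F$ with charge $q$, and $\rho(q)$ the total probability of that charge. Put
$$\rho_-(q)=\min_{0\le l<\ell}\rho(q+lq_0),\qquad m(j,q)=\Big\lfloor\frac{p_j\rho_-(q)}{t(q)}\Big\rfloor.$$
A *copy of type $(j,q)$* is a copy of the representation $z_j\mathfrak F_0$ in which vectors with $N_0=j\ell+l$ have charge $q+lq_0$. There is room in $\mathfrak F$ for $m(j,q)$ mutually orthogonal copies of every type. Indeed, the charge-$q$ sector has dimension $\rho(q)/t(q)$, and
$$\sum_{j,l}m(j,q-lq_0)\binom L{j\ell+l}t(q)\le\sum_{j,l}\binom L{j\ell+l}p_je^{-lE_0}\rho_-(q-lq_0)\le\rho(q).$$
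We obtain a possibly nonunital representation $\pi$, covariant for charge, with
$$\omega_0(\pi(z_j))=\omega_0(z_j)\sum_q\frac{m(j,q)t(q)}{p_j}\le\omega_0(z_j).$$

The law $\rho$ is a product of three binomial laws. As $L\to\infty$, it is asymptotically invariant in total variation under fixed translations, so $\sum_q\rho_-(q)\to1$. For $j\ell$ and $q$ within $L^{2/3}$ of their means,
$$p_j=e^{-LS(E_0)+o(L)},\qquad t(q)=e^{-L\sum_{i=1}^3w_iS(E_i)+o(L)}.$$
By (4), the rounding error $t(q)/p_j$ is exponentially small, and there are only polynomially many charges. Hence $\omega_0(\pi(1))\to1$. Fix $L$ so large that also $1-\omega_0(\pi(1))<\varepsilon^2/32$.

Now compare $\pi$ with the original inclusion of $\mathcal C$, both acting on the Fock space of the whole block. Each decomposes into copies of types $(j,q)$, apart from the null part of $\pi$. Let $M(j,q)$ and $M'(j,q)$ be the total probabilities of these copies, for the inclusion and for $\pi$ respectively. Their sums over $q$ are $\omega_0(z_j)$ and $\omega_0(\pi(z_j))$. After normalization, each is a mixture of translates of the law of the auxiliary charge, by vectors bounded independently of $R$. For large $R$, it follows that
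$$\sum_{j,q}|M(j,q)-M'(j,q)|<\varepsilon^2/16.$$
All copies of a given type have the same probability. Match as many as possible, and extend the resulting partial isometry to a unitary $v$ in each charge sector. The unmatched copies have total probability less than $\varepsilon^2/16$, so $\|vx^\circ v^*-\pi(x^\circ)\|_2<\varepsilon/2$. Finally, $\pi(x^\circ)$ has charge $q_0$ and is therefore odd. ∎

**Proposition 3.9.** *Add to the model a sheet $4$, with any energy $E_4$ and width $w_4>0$. Let $0<\varepsilon<1/4$, and fix $f\in C_c^\infty(\varepsilon,1-\varepsilon)$ on sheet $0$, with $0\le f\le1$ and $f=1$ on $[2\varepsilon,1-2\varepsilon]$.*

*There are $R$, $P$, and an interaction $V$ with test functions supported in the intervals $(0,w_i)$, such that each operator*
$$\alpha_1^V(a^*(f_\nu)),\qquad f_\nu(E)=P^{1/2}f(PE-\nu),\quad\nu=0,\dots,P-1,$$
*is within $5\varepsilon$ of the CAR algebra of those intervals on sheets $1,2,3,4$.*

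*Proof.* We first apply the code to a periodic array of blocks. Put $p=1-\varepsilon$, and choose $0\le\psi\in C_c^\infty(0,1)$ with $\sum_l\psi(E+lp)^2=1/p$. On each sheet other than $4$, the functions
$$w_i^{-1/2}\psi(E/w_i)\exp\!\big(2\pi\mathrm i\,jE/(pw_i)\big),\qquad j\in\mathbb Z,$$
are orthonormal. Those with $0\le j<Lw_i$ form an $L$-block. Its translates under $\tau$ by multiples of $\Theta=2\pi L/p$ are mutually orthogonal. Take $L,R,v$ from lemma 3.8. After adjusting a phase, write $v=e^{iW}$, with $W$ self-adjoint, charge-conserving, and $\omega_0(W)=0$.

A smooth function supported in $(\varepsilon,1-\varepsilon)$ equals $p^{1/2}\psi$ times its own $p$-periodization. So for each offset $\vartheta\in[0,\Theta]$ we can write $f=\sum_l\phi_l$, with $\phi_l$ in the block translated by $\vartheta+l\Theta$. The norms $\|\phi_l\|$ decay rapidly, uniformly in $\vartheta$. Define the words
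$$x_\vartheta(u)=\sum_le^{iuW_l}a^*(\phi_l)e^{-iuW_l},\qquad W_l=\tau_{\vartheta+l\Theta}(W).$$
Then $x_\vartheta(0)=a^*(f)$ and $x_\vartheta'=i\sum_l[W_l,x_\vartheta]$. Odd elements of different blocks are orthogonal. By lemma 3.8, $x_\vartheta(1)$ is therefore within $\varepsilon$ of an element $y_\vartheta$ of the CAR algebra of the intervals on sheets $1,2,3$.

Next we let the classical clock choose the offset. The function $s\mapsto[\tau_s(W),x_\vartheta(u)]$ and its derivative are $O((1+|s|)^{-2})$ in operator norm, uniformly in $\vartheta$ and $u\in[0,1]$. Let $\varphi$ be a smooth $\Theta$-periodic sum of nonnegative bumps of integral one, centered on $\Theta\mathbb Z$. If the bumps are narrow enough, then
$$\Big\|i\int\varphi(s-\vartheta)[\tau_s(W),x_\vartheta(u)]\,ds-x_\vartheta'(u)\Big\|<\varepsilon.$$

Apply lemma 2.9 to $F$, with a very tall tower. Set $c=\varphi(\xi)$ on the tower and $c=0$ elsewhere. Discard long end portions of the tower, of small total measure, and partition the rest finely according to $-\xi\bmod\Theta$. This gives disjoint indicators $e_1,\dots,e_J$ with $\|1-\sum e_j\|_2<\varepsilon$, together with offsets $\vartheta_j$. On the support of $e_j$, the function $c(s)$ is as close as we wish to $\varphi(s-\vartheta_j)$, on as long an interval about $0$ as we wish. Also $|c|\le\|\varphi\|_\infty$ everywhere. Writing $x_j=x_{\vartheta_j}$ and $y_j=y_{\vartheta_j}$, we can thus arrange, uniformly in $u$,
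$$\Big\|\sum_j\Big(i\int[\tau_s(W),x_j(u)]\otimes c(s)e_j\,ds-x_j'(u)\otimes e_j\Big)\Big\|_2\le2\varepsilon,\tag{5}$$
$$\Big\|\sum_j(x_j(1)-y_j)\otimes e_j\Big\|_2\le\varepsilon.\tag{6}$$
These norms are continuous in $c,e_j\in L^4$. We replace $c$ and the $e_j$ by clock polynomials, at an arbitrarily small extra cost in all three bounds.

Finally, we run $P$ copies of the code in narrow sub-bands, sharing one clock realized on $(0,w_4)$ in sheet $4$. On the intervals $(0,w_i)$ of the other sheets, the maps
$$\phi(E)\mapsto P^{1/2}\phi(PE-\nu w_i)$$
induce state-preserving embeddings $\iota_\nu$ of the CAR algebra, with disjoint one-particle supports. The maps $\tau_{Ps}\iota_\nu$ and $\iota_\nu\tau_s$ differ by a rotation of sheet $i$ through the angle $s\nu w_i$. By the middle relation in (4), this rotation is generated by a linear function of charge. Therefore $\tau_{Ps}\iota_\nu(W)=\iota_\nu\tau_s(W)$.

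Put
$$V_P=P^{-1}\sum_\nu\iota_\nu(W),\qquad V=c_PV_P.$$
We have $\langle V_P,\tau_tV_P\rangle=P^{-1}\langle W,\tau_{t/P}W\rangle$, so Wick's rule gives (3). For the path $X(u)=\sum_j\iota_\nu(x_j(u))e_{j,P}$,
$$\delta_VX=\sum_ji\int\iota_\nu([\tau_s(W),x_j])\,c(s)_Pe_{j,P}\,ds+\sum_j\iota_\nu(x_j)\,\delta_V(e_{j,P}).$$
By proposition 3.6, the last sum tends to zero, and $\|\delta_VX-X'\|_2$ tends to the left side of (5), uniformly in $\nu$. The endpoint $X(0)$ approximates $a^*(f_\nu)$, and by (6) the endpoint $X(1)$ approximates $\sum_j\iota_\nu(y_j)e_{j,P}$. Inequality (1) bounds the total error by $5\varepsilon$ for large $P$. ∎

**Proposition 3.10.** *Let $X,Y$ be non-null Borel subsets of two different sheets of $\Lambda$, and let $\kappa>1$, $\varepsilon>0$. There are non-null sets $X'\subset X$ and $Y'\subset Y$ with $h(Y')\le\kappa h(X')$, and $U\in\mathcal G$, such that*
$$\operatorname{dist}\big(U(a^*(\phi)),\mathcal A(Y')\big)^2\le\varepsilon\|\phi\|^2,\qquad\phi\in L^2(X').$$
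*The automorphism $U$ is supported on $X'\cup Y'$ and finitely many other sheets, which may be chosen freely.*

*Proof.* Choose a density point $E_0$ of $X$ and a density point $E_1\ne E_0$ of $Y$. By Steinhaus's theorem, for all large $k$ there are two further density points of $Y$ with $E_2-E_3=(E_0-E_1)/k$. Take $k$ so large that $(\log2)/k<S(E_0)$, and let $E_4$ be one more density point of $Y$.

On the positive solutions of $w_1+k(w_2-w_3)=1$, the sum $\sum_{i=1}^3w_iS(E_i)$ is unbounded above and has infimum less than $S(E_0)$. We can therefore choose rational widths satisfying (4), and a small $w_4$, with
$$\sum_{i=1}^4w_iS(E_i)<\kappa S(E_0).\tag{7}$$

We may assume that $\varepsilon$ is small. Apply proposition 3.9, and embed its intervals $(0,w_i)$ into $\Lambda$ by $E\mapsto E_i+\lambda E$. Put sheet $0$ in the sheet of $X$, sheets $1,\dots,4$ in the sheet of $Y$, and the auxiliary sheets in distinct other sheets. For small $\lambda>0$ the images are disjoint. The resulting embedding $\jmath_\lambda$ of CAR algebras obeys
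$$\tau_t\,\jmath_\lambda=\jmath_\lambda\,\gamma_t\tau_{\lambda t}.$$
Since $V$ is $\gamma$-invariant, $U=\alpha_1^{\lambda\jmath_\lambda(V)}\in\mathcal G$ satisfies $U\jmath_\lambda=\jmath_\lambda\alpha_1^V$.

Let $Y'$ be the part of $Y$ in its four intervals. As $\lambda\to0$, we have $\omega\circ\jmath_\lambda\to\omega_0$ pointwise. Because the $E_i$ are density points, the image of any fixed element on sheets $1,\dots,4$ approaches $\mathcal A(Y')$ in operator norm. Hence, for small $\lambda$ and every $\nu$,
$$\operatorname{dist}\big(U\jmath_\lambda(a^*(f_\nu)),\mathcal A(Y')\big)\le6\varepsilon.\tag{8}$$

On the sheet of $X$, the quadratic form $\phi\mapsto\|(1-\mathcal E_{Y'})U(a^*(\phi))\|_2^2$ is bounded and invariant under $e^{itE}$. It therefore equals $\int d(E)|\phi(E)|^2dE$ for a function $d\ge0$. Summing the squares of (8), we find that $d$ has integral at most $36\varepsilon^2\lambda$ over a subset of $(E_0,E_0+\lambda)$ of measure $(1-4\varepsilon)\lambda$. Thus
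$$X'=X\cap(E_0,E_0+\lambda)\cap\{d\le\varepsilon\}$$
has measure at least $(1-41\varepsilon)\lambda$ for small $\lambda$. By (7), $h(Y')\le\kappa h(X')$ when $\varepsilon$ and $\lambda$ are small.

To obtain the stated support, conjugate $U$ by swaps that move the parts of the five intervals outside $X'\cup Y'$ to other sheets. ∎

**Theorem 3.11 (Approximate embedding).** *Let $X,Y,K$ be Borel sets whose union misses infinitely many sheets. Suppose that $K$ is disjoint from $X\cup Y$ and that $h(X)\le h(Y)$. Given finitely many $x_j\in\mathcal A(X)$ and $\varepsilon>0$, there is $U\in\mathcal G$, fixing $\mathcal A(K)$ pointwise, with*
$$\operatorname{dist}(U(x_j),\mathcal A(Y))<\varepsilon\quad\text{for all }j.$$

*Proof.* Assume that $X$ is non-null, and swap it to unused sheets, leaving infinitely many free. By approximation, we may suppose that $X$ is relatively compact, that $h(X)<h(Y)$, and that the $x_j$ are polynomials in fields. Fix $\kappa>1$ with $\kappa h(X)<h(Y)$, and let $\varepsilon'>0$.

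Take a maximal family of pairs $(X_i,Y_i)$ satisfying the conclusion of proposition 3.10 for $\kappa,\varepsilon'$, with the $X_i\subset X$ disjoint and the $Y_i\subset Y$ disjoint. The family is countable. Since $\sum h(Y_i)<h(Y)$, a non-null part of $Y$ remains. By maximality, the $X_i$ cover almost all of $X$.

Take a large finite subfamily, and choose its automorphisms $U_i$ to use disjoint sets of free sheets. Their product $U$ fixes $\mathcal A(K)$. For $\phi\in L^2(X)$, the errors
$$(1-\mathcal E_{Y_i})U_i(a^*(1_{X_i}\phi))$$
are odd and belong to disjoint subsystems, so they are orthogonal. If the subfamily is large enough, then for each of the finitely many test functions in the $x_j$,
$$\|(1-\mathcal E_Y)U(a^*(\phi))\|_2^2\le2\varepsilon'\|\phi\|^2.$$
The operators $U(a^*(\phi))$ and their expectations are tidy, with norm and bandwidth bounded independently of $U$. By lemma 2.4 and telescoping, their adjoints and products are within $O(\sqrt{\varepsilon'})$ of $\mathcal A(Y)$. Take $\varepsilon'$ small. ∎

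**Remark 3.12.** An element of $\mathcal G$ may couple a subsystem to a large ancilla. We now replace the ancilla by a sparse comb of frequencies. Over short times the comb behaves like the original ancilla, but its correlations have echoes at long times. The clock will divide time into classes that are treated one after another, so that an interaction and its echoes are rarely active together.

**Theorem 3.13 (Small ancillas).** *Let $K\subset\Lambda$ be compact, $T\in\mathcal G$, $b_1,\dots,b_N\in\mathcal A(K)$, and $\varepsilon>0$. There are a relatively compact Borel set $Z$, disjoint from $K$, and $T'\in\mathcal G$ supported on $K\cup Z$, such that*
$$h(Z)<\varepsilon,\qquad|\langle b_k,T'(b_l)\rangle-\langle b_k,T(b_l)\rangle|<\varepsilon\quad\text{for all }k,l.$$

*Proof.* Choose relatively compact open sets with $K\subset O'\Subset O$ and $h(O\setminus K)<\varepsilon/3$. By approximation, assume that the $b_l$ are polynomials in fields with test functions in $C_c^\infty(O')$, and that $T=\alpha_1^{V_r}\cdots\alpha_1^{V_1}$.

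Let $\varepsilon'>0$. Proposition 3.2 gives piecewise linear paths of words $x_l(u)$, $0\le u\le r$, with $x_l(0)=b_l$ and
$$\sum_{i=1}^r\int_{i-1}^i\|\delta_{V_i}x_l-x_l'\|_2\,du<\varepsilon',\qquad\|x_l(r)-T(b_l)\|_2<\varepsilon'.\tag{9}$$
Fix expressions for all these words, choosing formally self-adjoint ones for the $V_i$. Realize the clock on a relatively compact interval $I$ with $h(I)<\varepsilon/3$, on a sheet not yet used.

To construct the comb, choose a smooth $0\le\chi\le1$ on $\Lambda$, equal to one on $O'$ and supported in $O$. Let $\zeta\ge0$ be a nonzero smooth function on $\mathbb R/2\pi\mathbb Z$, supported in a short open arc. Normalize $\chi(E)+(1-\chi(E))\zeta(\theta)$ to a smooth function $m(E,\theta)$ whose square has mean one in $\theta$ for every $E$. Put $m_P(E)=m(E,PE)$.

For a word $x$, let $x^P$ be obtained by multiplying every test function by $m_P$. In particular, $b_l^P=b_l$. If the arc is short enough, then for all large $P$ the test functions of the $V_i^P$ are supported in the union of $O$ and a relatively compact open set of entropy less than $\varepsilon/3$. Let $Z$ consist of this set, $O$, and $I$, with $K$ removed.

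Expanding $m^2$ in a Fourier series in $\theta$ gives
$$\big|\langle m_Pf,e^{itE}m_Pf'\rangle-\langle f,e^{itE}f'\rangle\big|\le C\sum_{\nu\ne0}\nu^{-2}(1+|t-\nu P|)^{-2}.\tag{10}$$
The same holds with $n(E)$ inserted. The left side vanishes if either function is supported in $O'$. By Wick's rule, inner products of the words $x^P$ converge to those of the words $x$. Moreover, the centered interactions
$$W_{i,P}=V_i^P-\omega(V_i^P)$$
satisfy (3). Indeed, each surviving pairing contains a contraction between the two factors, and by (10) its $L^1$ norm is bounded uniformly in $P$.

Let $c,e$ be clock polynomials, and write $\delta'=\delta_{c_PW_{i,P}}$. For a word $x$ not involving the clock's sheet, proposition 3.6 gives
$$\delta'(x^Pe_P)=\mathrm i\int[\tau_t(V_i^P),x^P]\,c(t/P)_Pe_P\,dt+o(1).$$
Expand the commutator by (2), and split each anticommutator according to (10). The main terms are integrable in $t$ uniformly in $P$, so they contribute $(\delta_{V_i}x)^Pc_Pe_P+o(1)$. In the term indexed by $\nu\ne0$, substitute $t=\nu P+t'$. Dominated convergence yields
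$$\limsup_{P\to\infty}\|\delta'(x^Pe_P)-(\delta_{V_i}x)^Pc_Pe_P\|_2\le C_x\sup_{\nu\in\mathbb Z\setminus\{0\}}\|c(\nu)e\|_2.\tag{11}$$
The constant does not depend on $c,e$, and it can be taken to be zero when $x=b_l$.

Partition $\mathbb R$ into $J$ intervals of equal standard Gaussian measure. Let $e_j$ indicate that $F(0)$ lies in the $j$th interval. These indicators are disjoint and sum to one, with
$$\|e_j\|_2=J^{-1/2},\qquad\|e_j(\nu)e_j\|_2=J^{-1}\quad(\nu\in\mathbb Z\setminus\{0\}).$$
Replace them by clock polynomials close to them in $L^4$. Let $T_j$ be the product of the time-one flows of $e_{j,P}W_{i,P}$, in the same order as in $T$, and put
$$T'=T_1\cdots T_J.$$
This automorphism is supported on $K\cup Z$.

Below, we abbreviate $e_{j,P}$ to $e_j$. The symbols $\approx$ and $\lesssim$ allow errors that, for fixed $J$, can be made arbitrarily small by improving the polynomials and then increasing $P$. Combining (1), (9), (11) and proposition 3.6, we obtain
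$$T'(e_j)\approx e_j,\qquad T_{j'}^{\pm1}(b_le_j)\approx b_le_j\quad(j'\ne j),$$
$$\|T_j(b_le_j)-x_l(r)^Pe_j\|_2\lesssim(\varepsilon'+CJ^{-1/2})J^{-1/2},\tag{12}$$
where $C$ is independent of $J$. Since $b_k$ is tidy, right multiplication by it is bounded for $\|\cdot\|_2$. Therefore
$$\begin{aligned}\langle b_k,T'(b_l)\rangle&\approx\sum_j\langle b_k,T'(b_le_j^2)\rangle=\sum_j\langle T'(e_j)b_k,T'(b_le_j)\rangle\\&\approx\sum_j\langle b_ke_j,T'(b_le_j)\rangle\approx\sum_j\langle b_ke_j,T_j(b_le_j)\rangle.\end{aligned}$$
In the last step, the factors to the right of $T_j$ nearly fix $b_le_j$, and the inverses of those to its left nearly fix $b_ke_j$.

By (12), the last sum differs from $\langle b_k,x_l(r)\rangle$ by $\lesssim\|b_k\|_2(\varepsilon'+CJ^{-1/2})$. In view of (9), it suffices to choose $\varepsilon'$ small, then $J$ large, then the polynomials, and finally $P$. ∎

**Theorem 3.14 (Isomorphism theorem).** *Let $H_1,H_2$ be self-adjoint operators with purely absolutely continuous spectrum on nonzero separable Hilbert spaces.*

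1. *There is a normal state-preserving embedding $\mathcal A_{H_1}\to\mathcal A_{H_2}$ intertwining the modular flows if and only if $h(H_1)\le h(H_2)$.*
2. *There is a state-preserving isomorphism $\mathcal A_{H_1}\to\mathcal A_{H_2}$ if and only if $h(H_1)=h(H_2)$.*

*Infinite entropy is allowed, and the maps can be chosen to preserve parity.*

*Proof.* A state-preserving isomorphism intertwines modular flows, so necessity follows from lemma 2.6. For sufficiency, realize the systems as $\mathcal A(X)$ and $\mathcal A(Y)$ on even-numbered sheets, and assume $h(X)\le h(Y)$.

Each map $\mathcal E_Y\circ U$, with $U\in\mathcal G$, defines a contraction from $\overline{\mathcal A(X)\Omega}$ to $\overline{\mathcal A(Y)\Omega}$. Let $\mathcal J$ be the weak operator closure of these contractions. It is nonempty, compact and metrizable. For $x\in\mathcal A(X)$ and $\eta>0$, the set
$$\mathcal O(x,\eta)=\{\Phi\in\mathcal J:\|\Phi(x\Omega)\|>\|x\|_2-\eta\}$$
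is open. We claim that it is dense.

Fix $U_1\in\mathcal G$, finitely many $x_j\in\mathcal A(X)$ including $x$, finitely many $y_j\in\mathcal A(Y)$, and $\varepsilon>0$. Theorem 3.11 gives $U_0\in\mathcal G$ moving every $x_j$ within $\varepsilon$ of $\mathcal A(Y)$. Choose a compact $K\subset Y$ with $h(Y\setminus K)>0$, and elements $b_j,y_j'\in\mathcal A(K)$, such that
$$\|U_0(x_j)-b_j\|_2<2\varepsilon,\qquad\|y_j-y_j'\|_2<\varepsilon.$$
Apply theorem 3.13 to $T=U_1U_0^{-1}$. We obtain $T'$ supported on $K\cup Z$, with $h(Z)\le h(Y\setminus K)$ and
$$|\langle y_k',T'(b_j)\rangle-\langle y_k',T(b_j)\rangle|<\varepsilon.$$

Each $T'(b_j)$ is within $\varepsilon$ of a finite sum of products $pq$, with $p\in\mathcal A(K)$ and $q\in\mathcal A(Z)$. Theorem 3.11 supplies $U_2\in\mathcal G$ which fixes $\mathcal A(K)$ and moves these finitely many $q$ as close as we wish to $\mathcal A(Y\setminus K)$. So $U=U_2T'U_0$ can be made to satisfy
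$$\operatorname{dist}(U(x_j),\mathcal A(Y))<4\varepsilon.$$
Since $U_2$ fixes $y_k'$,
$$\langle y_k',U(x_j)\rangle=\langle y_k',T'U_0(x_j)\rangle=\langle y_k',U_1(x_j)\rangle+O(\varepsilon),$$
with a constant depending only on the given $x_j,y_k$. For small $\varepsilon$, the contraction $\mathcal E_Y\circ U$ therefore lies in $\mathcal O(x,\eta)$ and in any prescribed neighborhood of $\mathcal E_Y\circ U_1$. This proves the claim.

By separability and Baire's theorem, the isometries are residual in $\mathcal J$. If $h(X)=h(Y)$, the same argument applies to adjoints, so the unitaries are residual.

Let $\Phi$ be an isometry in $\mathcal J$, obtained as the weak limit of $\mathcal E_Y\circ U_n$. Equality of norms forces $U_n(x)\Omega\to\Phi(x\Omega)$ in norm for every $x\in\mathcal A(X)$. The operators $U_n(x)$ are uniformly bounded, and $\Omega$ is cyclic for $\mathcal A'$. Applying this also to $x^*$, we see that $U_n(x)$ converges \*-strongly to an operator $\pi(x)$.

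The map $\pi$ is a unital \*-homomorphism which commutes with $\tau$ and parity. It preserves $\omega$, so it is injective and normal. Since $\pi(x)\Omega\in\overline{\mathcal A(Y)\Omega}$, we have $\pi(x)=\mathcal E_Y(\pi(x))\in\mathcal A(Y)$. If $\Phi$ is unitary, the same construction with $U_n^{-1}$ gives the inverse of $\pi$. ∎

**Corollary 3.15.** *The following pairs are all isomorphic:*

1. *the equilibrium states of free fermions with nearest-neighbor hopping on $\mathbb Z^d$, for any $d\ge2$, inverse temperature $\beta\in(0,\infty)$, and chemical potential;*
2. *the vacuum states on the wedge field algebras of free Dirac fields, for any mass and any spacetime dimension at least three.*

*In particular, each of these lattice systems has a half-sided modular inclusion: a proper von Neumann subalgebra $\mathcal N$, with $\Omega$ cyclic, such that $\tau_t(\mathcal N)\subset\mathcal N$ for $t\ge0$.*

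*Proof.* The hopping Hamiltonians have absolutely continuous spectrum of infinite multiplicity. For the wedge, $H$ is $2\pi$ times the boost generator [20], which also has this property. All the entropies are infinite, so theorem 3.14 applies. A null translate of the wedge into itself gives a half-sided modular inclusion, with cyclicity supplied by the Reeh–Schlieder theorem. Transport this inclusion to the lattice system. ∎
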